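\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title{A Global Shock-Free Solution for the Expansion of a Ball of Gas into Vacuum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the three-dimensional isentropic Euler equations for a uniform ball of gas that is released from rest into vacuum. The rarefaction wave issuing from the surface focuses at the center in finite time, and the gradient blows up there. For $5/3\le\gamma<3$, which includes the monatomic gas, we prove that neither a shock nor an interior vacuum ever appears. The solution is continuous for all positive time, locally Lipschitz except at the focus, and unique among weak solutions whose energy does not exceed the initial energy. We also find the exact logarithmic law of the density at the focus.
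\end{abstract}

\section{Introduction}

The isentropic Euler system in $\mathbb R^3$,
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\dv(\rho U)=0,\\
(\rho U)_t+\dv(\rho U\otimes U)+\nabla p=0,\qquad p=\rho^\gamma/\gamma,
\end{cases}
\end{equation}
with the initial data
\begin{equation}\label{data}
\rho=1\ \mbox{ for }|x|<1,\qquad \rho=0\ \mbox{ for }|x|>1,\qquad \rho U=0,
\end{equation}
describes the sudden expansion of a ball of gas into vacuum. Any radius, density and pressure constant reduce to these by scaling, so the problem has no small parameter. For the physical background see Stanyukovich \cite{St} and Zel'dovich and Raizer \cite{ZR}.

When the gas fills a wedge, the expansion is self-similar and well understood. For the pressure gradient model, Dai and Zhang \cite{DZ} constructed the smooth expansion of a quadrant. Lei and Zheng \cite{LZ} completed it by showing that no vacuum bubble opens at the corner. Li and Zheng \cite{LiZ} treated the wedge for the Euler system. These works use characteristic decompositions, which preserve the signs of suitable first derivatives of the solution.

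A ball brings in a new phenomenon. The head of the rarefaction wave converges to the center, reaches it at $t=1$ with infinite gradient, and is reflected. {\sl The question is whether this focusing produces a shock or a vacuum at the center, at once or at any later time.} We show that for $5/3\le\gamma<3$ it produces neither. The flow is continuous for all $t>0$, its density is positive exactly in the ball $|x|<1+2t/(\gamma-1)$, and
\[
1-\rho(t,0)\sim\frac{4}{(\gamma+1)\,|\ln(t-1)|}\qquad\mbox{as }t\downarrow1 .
\]
It is also the only admissible weak solution, symmetric or not. Here a distributional solution of \eqref{euler}, \eqref{data} is called {\it admissible} if $\rho\ge0$, its mass is bounded in time, and its energy $\int(\frac12\rho|U|^2+\frac{p}{\gamma-1})\,dx$ does not exceed the initial energy for almost every $t$. The full statement is Theorem \ref{main}, at the end of Section 5. Our proof does not cover $1<\gamma<5/3$ or $\gamma\ge3$.

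The problem has a long history of formal and numerical study. Greenspan and Butler \cite{GB} analyzed the vacuum front, and Greifinger and Cole \cite{GC} computed the flow. The neighborhood of the focus was studied asymptotically by Kazhdan \cite{Ka} and numerically by Valiyev and Kraiko \cite{VK}. We have not seen \cite{Ka}, and we claim no priority for the formal version of the logarithmic law.

On the rigorous side, Chen and Perepelitsa \cite{CP} obtain global radial weak solutions of finite energy by compensated compactness, a method that does not decide whether shocks occur. Global smooth solutions are known for small density with expanding velocity \cite{Se,Gr}, near affine motions \cite{HJ}, and for small radial data with a signed $1/r$ tail \cite{ASY}. Radial supersonic expanding waves are treated by invariant regions in \cite{CCW,CEHS}, and exterior rarefaction waves in \cite{Wa,Zh}. Nearly planar rarefaction waves that reach vacuum are constructed locally in time in \cite{JL}. To our knowledge, no earlier result shows that a rarefaction wave of finite strength passes through a spherical focus without a shock.

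We follow the approach of \cite{LZ}, integrating sign-preserving equations along characteristics. The sign we propagate is the convexity of the velocity potential in space and time. Focusing costs a derivative, so we must also propagate an inequality for third derivatives of the potential. Section 2 derives the equations and Section 3 constructs the invariant region. Section 4 controls the center, and Section 5 passes to the limit.

\section{Decomposition along characteristics}

Throughout we set
\[
\theta=\frac{\gamma-1}2\in\Big[\frac13,1\Big),\qquad a=\frac{1+\theta}2,\qquad b=\frac{1-\theta}2,\qquad \kappa=3a-2\in[0,1).
\]
Consider a smooth radial solution $U=u(t,r)x/r$, $r=|x|$, with sound speed $c=\rho^\theta>0$. Define
\[
\partial_\pm=\partial_t+(u\pm c)\partial_r,\quad R=-\partial_+\ln\rho,\quad S=-\partial_-\ln\rho,\quad
z=\frac cr,\quad \zeta=\frac ur,\quad M=\frac uc .
\]
The integral curves of $\partial_\pm$ are the plus and minus characteristics. System \eqref{euler} becomes
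\begin{equation}\label{uc}
\partial_+u=c(R-2\zeta),\quad \partial_-u=-c(S-2\zeta),\quad \partial_+c=-\theta cR,\quad \partial_-c=-\theta cS .
\end{equation}
Hence $u_r=\frac12(R+S)-2\zeta$, $c_r=\frac\theta2(S-R)$, and
\begin{equation}\label{zz}
\begin{aligned}
\partial_+z&=-z(\theta R+\zeta+z),&\qquad \partial_+\zeta&=z(R-3\zeta)-\zeta^2,\\
\partial_-z&=-z(\theta S+\zeta-z),& \partial_-\zeta&=-z(S-3\zeta)-\zeta^2 .
\end{aligned}
\end{equation}
The two characteristic fields satisfy
\begin{equation}\label{comm}
\partial_-\partial_+-\partial_+\partial_-=-N(\partial_+-\partial_-),\qquad N=a(R+S)-2\zeta .
\end{equation}
Applying \eqref{comm} to $\ln\rho$ and to $u$, we get
\begin{equation}\label{RS}
\begin{cases}
\partial_-R=-aR^2-bRS+\zeta(3R+S)-6\zeta^2+z(R-S),\\
\partial_+S=-aS^2-bRS+\zeta(3S+R)-6\zeta^2+z(R-S).
\end{cases}
\end{equation}

Let $\Phi$ be the potential, so that $\Phi_r=u$ and $\Phi_t=-\frac12u^2-c^2/(\gamma-1)$. Put $X=R-\zeta$ and $Y=S-\zeta$. In the basis $\partial_+,\partial_-$ the Hessian of $\Phi$ is
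\[
2c^2\begin{pmatrix}X&\zeta\\ \zeta&Y\end{pmatrix},
\]
and in the angular directions it is $\zeta$ times the identity. It is therefore positive definite exactly when
\begin{equation}\label{convex}
\zeta>0,\qquad s:=X/\zeta>0,\qquad D:=Y-\zeta/s>0 .
\end{equation}
On the axis $r=0$ we have $R=S=3\zeta$, so $s=2$ and $D=3\zeta/2$.

The linear wave equation shows why \eqref{convex} cannot propagate by itself. For its radial solutions $\Phi=\int_{-1}^1\psi(t+yr)\,dy$, the sign of the Hessian at the center is that of $\psi''(t)$. This information arrives through the third derivative $(\partial_t+\partial_r)^3(r\Phi)=8\psi''(t+r)$. We now find a nonlinear substitute for that quantity.

Assume \eqref{convex}. In the $(s,M)$ plane define
\begin{gather*}
P=(s-1)\big(a(s+1)^2-3s\big),\qquad A=s(1+s)+MP,\\
\Omega=s-1+\theta M(s+1),\qquad V=s+M(a-bs),\\
\cU=-A\,\partial_s+M\Omega\,\partial_M,\qquad \cV=V\partial_s-M(1-\theta M)\,\partial_M ,
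\end{gather*}
and define $k$ by $\partial_+s=-zA+\zeta k$. By \eqref{uc}--\eqref{RS}, on functions of $(s,M)$ we have
\begin{equation}\label{fields}
\partial_+=z\,\cU+\zeta k\,\partial_s,\qquad \partial_-=\frac zs\,\cU+\frac DM\,\cV .
\end{equation}
The pair $(D,k)$ satisfies
\begin{align}
\partial_+D&=\frac{\zeta^2}{s^2}\,k-\Big[aD+z+\zeta\Big(\frac{2a}s+bs+a-2\Big)\Big]D,\label{Deq}\\
\partial_-k&=-\frac zs\,\Gamma k+\frac DM\big[\beta-(M-2)k\big],\label{keq}
\end{align}
where
\[
\Gamma=3s-2+M\big(3as^2-(6-3a)s+1\big),\qquad \beta=as(s^2-1)+\kappa Ms\,(as^2-2bs+a).
\]

Equation \eqref{Deq} follows directly from \eqref{zz} and \eqref{RS}. For \eqref{keq}, put $L=\zeta k$ and $v=D/M$. Applying \eqref{comm} to $s$ gives
\[
\partial_-L=\partial_+\Big(vV-\frac{zA}s\Big)-N(\partial_+s-\partial_-s)+\partial_-(zA),
\]
in which
\[
N=aD+\zeta\Big(as+\frac as-2b\Big),\qquad
\partial_+v=\frac{zL}{s^2}-v\Big[aD+zs+\zeta\Big(as+\frac{2a}s-3b\Big)\Big].
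\]
Expand this with \eqref{fields}. The terms free of $L$ and $v$ cancel, and so do the terms in $v^2$. The coefficient of $L$ is $\partial_-\ln\zeta-z\Gamma/s-v(M-2)$. What remains is $zv$ times
\[
\cU V+\cV A-sV-M\Big(\frac as-b\Big)(V+A)=M\beta .
\]
This proves \eqref{keq}.

\section{An invariant region}

If $\beta$ were nonnegative, \eqref{Deq} and \eqref{keq} would preserve the signs of $D$ and $k$. But $\beta$ can be negative when $s<1$. We therefore replace $k>0$ by a stronger inequality $k>e(s,M)$. For $s>0$ and $M\ge0$ set
\begin{equation}\label{e}
e=\tfrac25\,m\,g\,F_+^3,\qquad F=1+s+M(1-s),
\end{equation}
where $F_+=\max\{F,0\}$ and
\[
m=\begin{cases}(1+M)^{-3},&M\le1,\\ \big(2M(M^2+3)\big)^{-1},&M\ge1,\end{cases}
\qquad
g=\max\Big\{1,\ \frac{2+1/s}{\max\{5/2,\ 2+M/3\}}\Big\}.
\]
The function $e$ is nonnegative and locally Lipschitz. It is smooth on each of finitely many closed pieces.

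\begin{lem}\label{barrier}
For $\frac13\le\theta\le1$, on each piece,
\[
{\rm(a)}\quad \cU e+\Gamma e\le0,\qquad\qquad {\rm(b)}\quad \mathcal Be:=\cV e+(M-2)e\le\beta .
\]
\end{lem}

\begin{proof}
Where $F\le0$ we have $e=0$, $s>1$ and $\beta\ge0$. So let $F>0$. Outside $Z=\{s\le2,\ sM\le3\}$ we have $g=1$. Put $q=-Mm'/m$, so that
\[
q=\frac{3M}{1+M}\quad(M\le1),\qquad q=\frac{3(M^2+1)}{M^2+3}\ge\frac{3M}{1+M}\quad(M\ge1).
\]
Put $j=M/(6+M)$ for $M\ge\frac32$, and $j=0$ otherwise. Note that $j(1-M/3)\le\frac1{10}$.

\medskip\noindent{\it Proof of} (a). One checks that $\cU F=F\,[M(2s-as^2-b)-s]$. It follows that $-(\cU e+\Gamma e)/e$ equals $\Sigma$ outside $Z$ and $\Sigma+j\Omega-\Lambda$ in $Z$, where
\[
\Sigma=2-M(3as+\kappa)+q\Omega,\qquad
\Lambda=\frac{1+s}{2s+1}+\frac{MP}{s(2s+1)}=1-\frac{s^2-MP}{s(2s+1)} .
\]
These expressions are affine in $\theta$, so it suffices to treat $\theta=1$ and $\theta=\frac13$.

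Let $\theta=1$. Then $P=(s-1)(s^2-s+1)$, $j\Omega\ge0$, and
\[
\Sigma\ge 1+\frac{(1-M)(1-2M)}{1+M}.
\]
The right side is at least $1$ for $M\le\frac12$, at least $\frac{11}{12}$ for $\frac12\le M\le1$, and at least $(2+M)/3$ for $M\ge1$. For $s\le1$ we have $P\le-\frac34(1-s)$. For $1\le s\le2$ we have $0\le P\le s^2-1\le s(2s+1)/3$. Hence in $Z$ we have $\Lambda\le1$, $\Lambda\le\frac{11}{12}$ and $\Lambda\le(2+M)/3$ in the three ranges of $M$, respectively.

Let $\theta=\frac13$. Then $P=\frac13(s-1)(2s-1)(s-2)$. For $M\le1$,
\[
\Sigma=1+\frac{(1-M)(1-M+sM)}{1+M}\ge1,
\]
and $\Lambda\le1$ in $Z$ because $P\le s^2$ there. For $M\ge1$,
\[
\Sigma=\frac{M^2-2M+3}{M^2+3}\,F\ge0.42\,F,\qquad F=2+(M-1)(1-s).
\]
There are three cases in $Z$.
\begin{itemize}
\item If $s\le\frac12$, then $P/s\le s-\frac12$. So $\Lambda\le\frac34$, while $\Sigma+j\Omega\ge0.84$.
\item If $\frac12\le s\le1$, then $\Omega\ge0$ and $8(2s-1)(2-s)\le3s(2s+1)$. So $\Lambda\le\frac34+\frac18M(1-s)\le0.42F$.
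\item If $1\le s\le2$, then $P\le0$ and $\Lambda\le\frac23-\frac1{15}(s-1)$. For $M\le\frac32$ this is below $0.42F$. For $M\ge\frac32$ we have $F\ge M+3/M-2>1.4$ and $j\Omega\ge\frac15$, so $\Sigma+j\Omega>\frac23$.
\end{itemize}

\noindent{\it Proof of} (b). We have $\mathcal Be=\frac25mgF^2(J-\delta F)$, where
\[
J=F\,[M-2+q(1-\theta M)]+3\,\cV F
\]
is affine in $s$, and $\delta=-\cV\ln g$. Outside $Z$, $\delta=0$. In $Z$,
\[
\delta=\frac{V}{s(2s+1)}-j(1-\theta M)\ge\frac1{2s+1}-j\Big(1-\frac M3\Big)>0 .
\]

{\it Case $M\ge1$.} The function $g$ is nonincreasing in both variables, and $(1+s)F_s+2MF_M=F-2Ms$. Thus
\[
\partial_a\mathcal Be=M\,[(1+s)e_s+2Me_M]\le Me\,(3-2q)\le0 .
\]
Also $\beta\ge\frac23s(s^2-1)$, since $a=\frac23+\frac\kappa3$ and $as^2-2bs+a\ge\frac12$. So we may take $\theta=\frac13$. With $Q=(M-1)(M+3)/(M^2+3)$,
\[
J|_{s=1}=-(M^2+1)Q,\quad J|_{s=0}=-(1+M)(M-Q),\quad J_s=3-M-(M-1)Q\le2 .
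\]
If $s\ge1$, then $F\le2$, $m\le\frac18$ and $g\le\frac65$, so $\mathcal Be\le\frac{12}{25}(s-1)\le\beta$.

If $s\le1$, comparing the endpoint values gives $-J\ge\frac12(M^2-1)(1+s)$. We have $F=2s+(M+1)(1-s)$, so $F\ge2$ and $F^2\ge8(M+1)s(1-s)$. For $M\le3$ we also have $g\delta\ge\frac{12}{25s}\ge\frac{48}{25}s(1-s^2)$, because $V/s\ge1+M/3$. Therefore
\[
-\mathcal Be\ge\frac{\frac45(M+1)(M^2-1)+3\cdot\mathbf 1_{\{M\le3\}}}{M(M^2+3)}\,s(1-s^2)\ge\frac23s(1-s^2).
\]
The last step holds because $M^3+6M^2-21M+\frac{33}2\ge7M^2-21M+\frac{33}2>0$ for $M\ge1$, and $M^3+6M^2-21M-6>0$ for $M\ge3$.

\smallskip
{\it Case $M\le1$.} We prove the stronger bound $\mathcal Be\le as(s^2-1)$. Put $\omega=\frac{1-M}{1+M}\in[0,1]$ and $G=1+\omega s$. Then $\mathcal Be=\frac25gG^2(\hat J-\delta G)$, where
\[
\hat J=\frac J{1+M}=s-1+2\omega(1-\omega)s-\frac{2\omega^2}{1+\omega}+\kappa M\big[\omega+(\omega^2+\omega-1)s\big].
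\]
We have $\frac{2}{1+\omega}=1+M$ and $M(2\omega-1)\le\frac1{12}$. Hence for $s\ge1$,
\begin{equation}\label{Jb}
\hat J\le s-1+2\omega s-\omega^2(2s+1)+\frac{\kappa s}{12}.
\end{equation}
Below we use $w^2(K-w)\le\frac4{27}K^3$ for $w,K\ge0$, and $a=\frac23(1+\frac\kappa2)$.

(i) Let $s\ge\frac32$, and put $y=1/s$. By \eqref{Jb}, $(\hat J+G)/s\le K+\frac\kappa{12}$ with $K=1+\frac9{8+4y}$. Thus
\[
\mathcal Be\le as^3\,\frac{4K^3}{45}\,\frac g{(1+\delta)^2}.
\]
For $y\le\frac12$ we have $g=1$. The convex function $4K^3/45$ lies below $1-y^2$ at $y=0$ and $y=\frac12$, hence in between. For $\frac12\le y\le\frac23$ we have $K\le1.9$, $g\le\frac{16}{15}$ and $\delta\ge\frac15$, so $\mathcal Be\le\frac12as^3\le as^3(1-y^2)$.

(ii) Let $1\le s\le\frac32$. By convexity,
\[
\delta G\ge\frac G{2s+1}\ge\frac{1+\omega}3-\frac{2-\omega}9(s-1).
\]
With \eqref{Jb}, this bounds $\hat J-\delta G$ by an affine function of $s$. Its value at $s=1$ is $\frac53\omega-3\omega^2-\frac13+\frac\kappa{12}<0$. Its value at $s=\frac32$ is
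\[
\tfrac5{18}+\tfrac{47}{18}\omega-4\omega^2+\tfrac\kappa8\le2.1+\tfrac\kappa8-(1+\omega).
\]
So $\hat J-\delta G$ is at most $2(s-1)$ times the last quantity. Since $G^2\le\frac12(1+\omega)^2s(s+1)$ and $g\le\frac65$,
\[
\mathcal Be\le\tfrac{12}{25}\cdot\tfrac4{27}\big(2.1+\tfrac\kappa8\big)^3s(s^2-1)\le as(s^2-1).
\]

(iii) Let $s\le1$. The desired bound is affine in $\theta$, so again let $\theta=\frac13$ or $1$. Since $\delta G$ decreases in $s$,
\[
\delta G-\hat J\ge\tfrac13(1+\theta M)(1+\omega)-\hat J=:n_0(1-s)+n_1s .
\]
For $\theta=\frac13$ we have $n_0\ge\frac{13}9$ and $n_1\ge\frac15$, because
\[
45(1+\omega)\big(n_1-\tfrac15\big)=90\,\omega\big(\omega-\tfrac14\big)^2+\big(145\omega^2-\tfrac{597}8\omega+11\big)>0 .
\]
For $\theta=1$ we have $n_0\ge\frac{19}{12}$ and $n_1\ge\frac25$, because
\[
15(1+\omega)\big(n_1-\tfrac25\big)=45\,\omega\big(\omega-\tfrac12\big)^2+\big(90\omega^2-\tfrac{329}4\omega+19\big)>0 .
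\]
In both cases $n_0n_1\ge(25a/32)^2$. As $G\ge1$ and $g=\frac{2(2s+1)}{5s}$, we obtain
\[
-\mathcal Be\ge\frac a4\,\frac{2s+1}s\sqrt{s(1-s)}\ge as(1-s^2).
\]
The last step says that $\frac{1+s}{2s+1}\sqrt{s^3(1-s)}\le\frac14$. The two factors are at most $1$ and $\frac14$ for $s\le\frac12$, and at most $\frac34$ and $\frac13$ for $s\ge\frac12$.
\end{proof}

Now put
\[
H=\zeta M(k-e)=M\partial_+s+\zeta A-\zeta Me .
\]
This function is continuous up to the axis, where it equals $6\zeta$.

\begin{lem}\label{inv}
Consider a smooth radial solution with $c>0$ on $0\le r\le r_*(t)$, where $r_*>0$ is a minus characteristic. If \eqref{convex} and $H>0$ hold at $t=0$, then they hold as long as the solution is smooth.
\end{lem}

\begin{proof}
The conditions are open. Suppose they hold for $t<T$ and that the solution is smooth up to $T$. Along a characteristic, the derivative of $e$ agrees almost everywhere with that of one of its smooth pieces. So \eqref{fields}, \eqref{keq} and Lemma \ref{barrier} give
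\[
\partial_-(k-e)\ge-\Big[\frac zs\Gamma+\frac DM(M-2)\Big](k-e).
\]
Equivalently,
\[
\partial_-H\ge\big[(4-a)\zeta-3aX-2bY\big]H .
\]
The singular quantity $z$ has disappeared, so the coefficient is bounded up to the axis. Hence $H$ has a positive lower bound for $t<T$. In particular $\zeta(T,0)>0$, which gives \eqref{convex} on the axis at time $T$.

Off the axis, follow the plus characteristic for a short time before $T$. We have $\partial_+\zeta\ge-(2z+\zeta)\zeta$, so $\zeta>0$ at time $T$. In \eqref{Deq} we have $k>0$, and the bracket is bounded because $D+\zeta/s=Y$. So $D$ stays bounded away from zero, and so does $X\ge\zeta^2/Y$. Thus \eqref{convex} holds at time $T$, and $H>0$ there by continuity.
\end{proof}

\section{Passage through the center}

We now approximate \eqref{data} from inside the invariant region. Constants $C$ depend only on $\gamma$, and constants $C_T$ also on a time $T$. Neither depends on the small parameter $\epsilon$.

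\subsection*{Approximate solutions}

Let $\ell=\exp(-\epsilon^{-2})$. Choose a smooth convex function $u_\epsilon$ with $u_\epsilon=\epsilon r$ for $r\le1$ and $u_\epsilon'=1/\epsilon$ for $r\ge1+\ell$. Put
\[
c_\epsilon(r)=1-\theta\int_0^r\Big(u_\epsilon'(y)-\frac{u_\epsilon(y)}y\Big)dy .
\]
This function is nonincreasing and reaches the value $\epsilon$ at some $r_\epsilon=1+O(\epsilon)$. On $[0,r_\epsilon]$ we have $c_\epsilon+\theta u_\epsilon=1+O(\epsilon)$. We take $(c_\epsilon,u_\epsilon)$ as initial data on $r\le r_\epsilon$.

For these data $X=2u_\epsilon'$ and $Y=2\zeta$. So $s\ge2$, $D=(2-1/s)\zeta$, and \eqref{convex} holds. Since $X_r\ge0$, we have $2cs_r\ge-zs(s-2)$. From $\zeta k=\partial_-s+2cs_r+zA$ and \eqref{fields},
\[
k\ge\frac{4s-2}M+\frac{(s-1)P+(2s-1)(a-bs)}s\ge\frac{4s-2}M+\frac{(2s-1)(s-2)^2}3 .
\]
The second inequality holds because the middle expression increases with $a$. On the other hand, $e\le\frac25(1+s)^3$ for $s\ge2$. For $r\le1+\ell$ we have $M\le3\epsilon$, and for $r\ge1+\ell$ we have $s\ge1/(2\epsilon)$. In both cases $k>e$ when $\epsilon$ is small, so Lemma \ref{inv} applies.

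We solve the equations on $0\le r\le r_*(t)$, where $r_*$ is the minus characteristic from $r_\epsilon$. In the unknowns $(c/\theta,U)$ the system is symmetric hyperbolic \cite{MUK}. So a smooth solution exists locally, and it continues as long as its $C^1$ norm is bounded \cite[Chapter 2]{Ma}. This criterion applies on our domain as long as $r_*$ is bounded above and away from zero. Indeed, no wave enters through $r=r_*(t)$, so the boundary terms in the $H^n$ energy estimates have the favorable sign. One restarts by extending the data smoothly to $\mathbb R^3$.

While the solution is smooth, Lemma \ref{inv} gives $R,S>\zeta>0$. By \eqref{uc}, $c$ decreases along both families, and
\begin{equation}\label{RI}
\partial_\pm(u\pm c/\theta)=\mp2c\zeta .
\end{equation}
Hence $0<c\le1$, $0\le u\le4$ and $r_*\ge1$. On bounded time intervals,
\begin{equation}\label{edge}
r_*(t)=1+t/\theta+O(\epsilon),\qquad c\le\epsilon\ \mbox{ and }\ u=1/\theta+O(\epsilon)\ \mbox{ on }r=r_*(t).
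\end{equation}

\subsection*{A lower bound for the density}

Let $\xi=R/z$ and $\eta=S/z$. Both are at least $M$. From \eqref{uc}--\eqref{RS},
\begin{equation}\label{xi}
\begin{aligned}
z^{-1}\partial_-\xi&=-(a\xi^2-4M\xi+6M^2)-(1-M-\kappa\xi)\eta,\\
z^{-1}\partial_+M&=(1+\theta M)\xi-2M .
\end{aligned}
\end{equation}
We claim that, with $\lambda=\frac5{3\theta}$ and $\mu=\frac12+\frac\theta{30}$,
\begin{equation}\label{log}
\xi\ln z<\lambda,\qquad M\ln z<\mu\lambda .
\end{equation}
These inequalities hold at $t=0$, near the axis, and wherever $z\le1$. Consider a point where one of them first fails, and put $f=\lambda/\ln z$.

Suppose that $M=\mu f$ and $\xi\le f$ there. Then
\[
z^{-1}\partial_+(M-\mu f)=(1+\theta M)\xi-2M-\frac{\mu f^2}\lambda(1+M+\theta\xi).
\]
This is affine in $\xi$ and negative at $\xi=0$. At $\xi=f$, with $\varphi=\theta f$, it equals
\[
f\Big[-\frac\theta{15}+\frac\mu5\Big(2\varphi-3\Big(1+\frac\mu\theta\Big)\varphi^2\Big)\Big]\le\frac{f\theta}{15}\Big[\frac\mu{\theta+\mu}-1\Big]<0 .
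\]
A negative derivative is impossible at a first failure.

Suppose instead that $\xi=f$ and $\nu:=M/\xi\le\mu$. Then
\[
z^{-1}\partial_-\Big(\ln z-\frac\lambda\xi\Big)=1-\nu\xi-\lambda(a-4\nu+6\nu^2)-\frac\eta{\xi^2}\big[\theta\xi^2-\lambda(\nu+\kappa)\xi+\lambda\big].
\]
The bracket is positive, since $\nu+\kappa\le\frac{23}{15}\theta$ gives $\lambda(\nu+\kappa)^2<4\theta$. Now use $\eta\ge\nu\xi$ and $(1+\theta)\xi+\lambda/\xi\ge2\sqrt{(1+\theta)\lambda}$. The right side is then at most
\[
-\lambda\Big[5\nu^2-\chi\nu+\frac{10-2\theta}{20}\Big],\qquad \chi=\frac{7+3\theta}2-2\sqrt{\frac{3\theta(1+\theta)}5}.
\]
The function $\chi$ is positive and convex in $\theta$. It lies below the concave function $\sqrt{10-2\theta}$ at $\theta=\frac13$ (where $\chi<2.97$) and at $\theta=1$ (where $\chi<2.81$), hence in between. So the derivative is again negative, and \eqref{log} follows.

Since $a\ge\frac23$, the quadratic form in \eqref{xi} is nonnegative. Thus $\partial_-\xi\le-S/2$ wherever $\xi\le\frac14$. Consequently, once $\xi$ takes a value $\xi_0\le\frac14$ on a minus characteristic,
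\begin{equation}\label{trap}
\xi\le\xi_0\quad\mbox{and}\quad\int S\,dt\le2\xi_0\quad\mbox{on the rest of that characteristic.}
\end{equation}
On the initial stretch where $\xi>\frac14$, \eqref{log} gives $z<z_1:=\exp(4\lambda)$. Then $\partial_-\zeta\le\zeta(2z-\zeta)$ gives $\zeta\le2z_1$ there. So at every point either $z\le z_1$ and $\zeta\le2z_1$, or $\zeta\le R\le z/4$.

Next we have
\[
\partial_+(S-3z)=-aS^2+(3\zeta-z)S-6\zeta^2+3z(\zeta+z)+R\big[\zeta+(1+3\theta)z-bS\big].
\]
If $S-3z$ equals a large constant, this is negative in both alternatives. In the first we use $b>0$. In the second it is at most $(-6+\frac{15}4+\frac{17}{16})z^2$. Hence $S\le C+3z$. On the initial stretch, \eqref{RS} now gives $\partial_-R\le C-aR^2/2$. We conclude that
\begin{equation}\label{upper}
S\le C(1+z),\qquad R\le C\big(1+z+\min\{1/t,\,1/\epsilon\}\big).
\end{equation}

Let the minus characteristic through $(t,r)$ start at $(0,r_0)$. Since $S\le C$ on its initial stretch, \eqref{trap} gives $c(t,r)\ge c_\epsilon(r_0)\exp(-C(1+t))$. If $r_0\le1$, then $c_\epsilon(r_0)=1$. If $r_0>1$, then by \eqref{RI} the speed of the characteristic is at least $(1-2c_\epsilon(r_0))/\theta-C\epsilon$. Therefore
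\begin{equation}\label{lower}
c(t,r)\ge\exp(-C(1+t))\Big(\min\Big\{1,\frac{\theta}{2t}\Big(1+\frac t\theta-r\Big)\Big\}-C\epsilon\Big).
\end{equation}

\subsection*{The gradient near the axis}

Fix $T\ge2$ and let $t\le T$. By \eqref{lower}, $c\ge2c_0$ for $r\le1$, with $c_0=c_0(T)>0$. Let $\alpha\le\frac1{14}$ be a small number, fixed below. By \eqref{log} there is $r_1\le\frac12$, independent of $\epsilon$, such that $\xi\le\alpha$ for $r\le r_1$. In this strip $c\pm u\ge c_0$.

Let $W=\partial_+R+2zR-7R^2$. Apply $\partial_+$ to the first equation of \eqref{RS} and use \eqref{comm}. This gives
\begin{equation}\label{W}
\partial_-W=(z-3aR-S+5\zeta)W-4bzR^2-a(7+a)R^3+\mathcal P .
\end{equation}
Here $\mathcal P$ is a cubic form in $R,S,\zeta,z$, each monomial of which contains $S$ or $\zeta$. The terms in $S^2$ cancel. The terms in $z^2$ cancel too, since $\partial_+R$ contributes $-2z^2(R-S)$ and $2zR$ contributes $2z^2(R-S)$. Hence $|\mathcal P|\le CSR(z+R)$.

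For $r\ge r_1$ the quantities $z,\zeta,S$ are bounded, so $\partial_-W\le C_T(1+W)$ where $W\ge0$. At $t=0$ we have $W\le6\epsilon z$ for $r\le1$. For $r\ge1+\ell$ we have $u_\epsilon''=0$, so $W\le C(1+R)-7R^2\le C$. Call a minus characteristic {\it exceptional} if it starts in $[1,1+\ell]$, and put $\Theta=W/z$. At the first point of a minus characteristic in the strip we thus have $\Theta\le C_T$, unless it is exceptional. In that case $\Theta\le C_{T,\epsilon}$.

In the strip, \eqref{W} gives $\partial_-\Theta\le CS(\Theta+R)$ where $\Theta\ge0$. By \eqref{trap},
\begin{equation}\label{in}
\Theta\le C_T+C\alpha\sup R ,
\end{equation}
where the supremum is over the backward minus characteristic within the strip. For an exceptional characteristic, $C_{T,\epsilon}$ replaces $C_T$. Along plus characteristics in the strip,
\[
\partial_+R\le z(\Theta-R),\qquad \partial_+S\le z(2R-S/2).
\]
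On the axis $R=S=\Theta/2$, and at $t=0$ we have $R=S=3\epsilon$. So, with suprema over the backward plus characteristic,
\begin{equation}\label{out}
R\le\max\{3\epsilon,\ \sup\Theta\},\qquad S\le4\sup R .
\end{equation}
Fix $\alpha$ so that $4C\alpha\le c_0$ in \eqref{in}. Then \eqref{upper}, \eqref{in} and \eqref{out} give $R,S\le C_{T,\epsilon}$ everywhere. These quantities control the $C^1$ norm. Hence each approximate solution is smooth for all time.

It remains to remove the dependence on $\epsilon$. Inside the minus characteristic from $r=1$ lies the {\it core}, where $u=\epsilon r/(1+\epsilon t)$ and $\rho=(1+\epsilon t)^{-3}$. Its boundary is $r=1-t+O(\epsilon)$. For $r\ge\epsilon$, \eqref{upper} gives $|(u-c)_r|\le C/\epsilon$. So the exceptional characteristics stay within $\ell\exp(C/\epsilon)\le\epsilon$ of the core until its radius is $\epsilon$. They all reach the axis before a time $t_\epsilon=1+O(\epsilon)$.

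Let $\mathcal M$ be the supremum of $(t-t_\epsilon)_+R$ over the strip. Since $rR\le1$ there,
\[
R\le\frac{\mathcal M+1}{(t-t_\epsilon)_++r}.
\]
Take a point of the strip with $\tau=t-t_\epsilon>0$. On its backward minus characteristic the last denominator is at least $c_0\tau$. So \eqref{in} gives $\Theta\le C_T+(\mathcal M+1)/(4\tau)$ at that point.

If $r\ge c_0\tau/2$, then $\tau(R+S)\le C_T$ by \eqref{upper}. Otherwise the backward plus characteristic reaches the axis after time $t_\epsilon+\tau/2$, and \eqref{out} gives $\tau R\le C_T+(\mathcal M+1)/2$. Hence $\mathcal M\le C_T$. Using \eqref{out} again for $S$, we obtain
\begin{equation}\label{axis}
R+S\le\frac{C_T}{t-t_\epsilon}\qquad\mbox{for }t_\epsilon<t\le T,\ r\le r_1 .
\end{equation}

\section{The limit solution and its vacuum boundary}

Extend $(c,u)$ to $r>r_*(t)$ by their boundary values. By \eqref{upper}, \eqref{axis} and the formulas in the core, a subsequence converges as $\epsilon\to0$, locally uniformly on $\{t>0\}$ minus the focus $(t,x)=(1,0)$. With $d=|t-1|+|x|$, the limit satisfies
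\begin{equation}\label{lip}
|\nabla_{t,x}(c,U)|\le C_T\Big(\frac1t+\frac1d\Big)\qquad\mbox{for }0<t\le T .
\end{equation}
It equals $(1,0)$ for $r\le1-t$. By \eqref{edge}, $c=0$ and $u=1/\theta$ for $r\ge1+t/\theta$. By \eqref{lower}, $c>0$ for $r<1+t/\theta$.

With $h=c^2/(\gamma-1)$, the equations
\begin{equation}\label{ae}
U_t+U\cdot\nabla U+\nabla h=0,\qquad h_t+U\cdot\nabla h+c^2\dv U=0
\end{equation}
hold almost everywhere, also in the vacuum. The Hessian of $\Phi$ is nonnegative almost everywhere, and in particular $\nabla U\ge0$. The limit is bounded, and $\rho=c^{1/\theta}$ and $U$ are locally Lipschitz off one point. So it is a weak solution of \eqref{euler}, \eqref{data} that conserves energy.

\subsection*{The focus}

We argue with the approximate solutions and let $\epsilon\to0$ first. For $t\le2$ and small $r$, \eqref{log} and \eqref{lower} give
\begin{equation}\label{slice}
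u\le\xi\le\frac C{|\ln r|},\qquad -\partial_r\ln\rho\le\frac\xi{2r}\le\frac C{r|\ln r|}.
\end{equation}
Note also that $t+r$ is nondecreasing along minus characteristics.

Take a point with $d$ small, and follow its minus characteristic back to time $1-d$. There $r\le2d$, and the core has radius $d+O(\epsilon)$. So \eqref{slice} gives $-\ln\rho\le C/|\ln d|$ there. By \eqref{trap} the same bound, with a larger constant, holds at the original point. Hence the limit is continuous at the focus, with $\rho=1$ and $u=0$ there.

For the exact rate, let $\tau>0$ be small and put $L=|\ln\tau|$. Consider the minus characteristic that ends at $(1+\tau,0)$. It starts at some $r_0>1+\ell$, where $1/\xi\le\epsilon$. For $t\le1$ it satisfies $1-t-O(\epsilon)\le r\le1-t+\tau$. At time $t_1=1-\tau L$, \eqref{slice} gives $-\ln\rho\le C/L^2$ on it. Therefore
\[
\int_0^{t_1}S\,dt\le\frac C{L^2},\qquad \int_0^{t_1}z\,dt=(1+o(1))L .
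\]
By \eqref{xi} and $M\le\eta$, we have $\partial_-(1/\xi)=az+O\big(S(1+1/\xi)^2\big)$. As long as $1/\xi\le2L$, the error term has a bounded integral. So $1/\xi=(1+o(1))aL$ at time $t_1$.

After $t_1$ we have $\xi\le C/L$ by \eqref{trap}, and
\[
\partial_-\xi=-a\xi R-(1+O(1/L))S .
\]
On this stretch $c_0(1+\tau-t)\le r\le2\tau L$. With \eqref{axis} this gives $R\le C\min\{1/(rL),1/\tau\}$, so $\int R\,dt\le C(\ln L)/L$. Since $\xi=0$ on the axis, we find $\int S\,dt=(1+o(1))/(aL)$ on this stretch. As $a=(\gamma+1)/4$, it follows that
\begin{equation}\label{law}
\lim_{t\downarrow1}\ \big(1-\rho(t,0)\big)\,|\ln(t-1)|=\frac4{\gamma+1}.
\end{equation}

\subsection*{Uniqueness}

We use the relative energy method of Dafermos \cite{Da} and DiPerna \cite{Di}, as Chen and Chen \cite{CC} did for planar rarefaction waves with vacuum. Let $(\tilde\rho,\tilde U)$ be any admissible weak solution, and let $E_0$ be the initial energy. Its density, momentum and fluxes are integrable, so bounded Lipschitz test functions are allowed. Its mass is conserved. After a change on a null set of times, $\tilde\rho$ and $\tilde\rho\tilde U$ are continuous in $t$ when tested against bounded continuous functions. Put
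\[
I(t)=E_0+\int\Big[\tilde\rho\Big(\frac{|U|^2}2-h\Big)-\tilde\rho\,\tilde U\cdot U+p(\rho)\Big]dx .
\]
By admissibility, for almost every $t$,
\begin{equation}\label{rel}
I(t)\ge\int\Big[\frac12\tilde\rho\,|\tilde U-U|^2+\frac{\Pi}{\gamma-1}\Big]dx,\qquad
\Pi=p(\tilde\rho)-p(\rho)-c^2(\tilde\rho-\rho)\ge0 .
\end{equation}

The function $I$ is continuous for $t>0$, including at $t=1$. Also $I(0+)=0$. To see this, note that $U$ and $h$ are bounded, that they keep their initial values on $|x|\le1-t$, and that the mass of $\tilde\rho$ outside this ball tends to zero with $t$.

On $(0,1)$ and on $(1,\infty)$, \eqref{lip} allows us to test with $U$ and $\frac12|U|^2-h$. Using \eqref{ae} we obtain
\[
I'(t)=-\int\Big[\tilde\rho\,(\tilde U-U)\cdot\nabla U\,(\tilde U-U)+\Pi\,\dv U\Big]dx\le0,
\]
because $\nabla U\ge0$. So $I\le0$, and \eqref{rel} gives $\tilde\rho=\rho$ and $\tilde\rho\tilde U=\rho U$. This completes the proof of our main result.

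\begin{thm}\label{main}
Let $5/3\le\gamma<3$. The problem \eqref{euler}, \eqref{data} has exactly one admissible weak solution $(\rho,\rho U)$ on $[0,\infty)\times\mathbb R^3$. It is spherically symmetric and conserves energy. Extend its velocity to the vacuum by $U=\frac2{\gamma-1}\frac x{|x|}$. Then:
\begin{itemize}
\item[\rm(i)] There is no shock. The sound speed and the velocity are continuous for $t>0$. They are locally Lipschitz away from the single point $(t,x)=(1,0)$, with the bound \eqref{lip}.
\item[\rm(ii)] There is no interior vacuum. For every $t>0$, $\rho(t,x)>0$ if and only if $|x|<1+2t/(\gamma-1)$.
\item[\rm(iii)] The velocity potential is a convex function of $(t,x)$.
\item[\rm(iv)] The central density obeys \eqref{law}. In particular, the solution is not H\"older continuous at $(1,0)$ with any exponent.
\end{itemize}
\end{thm}

\end{document}
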